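\documentclass[11pt,a4paper,twoside]{article}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tM}{\tilde M}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Marked length spectrum rigidity of higher genus compact analytic surfaces with no conjugate points}
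\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setlength{\parskip}{0.5ex plus 0.5ex minus 0.2ex}
\maketitle

\begin{abstract}
We prove that two real-analytic metrics without conjugate points on an orientable compact higher genus surface are isometric if they have the same marked length spectrum. Nothing is assumed about the sign of the curvature, focal points or the Green bundles. It follows that such a surface is determined by the topological conjugacy class of its geodesic flow, and up to scale by the orbits of its horocyclic flow. The conformal structure is recovered by analytic continuation along a family of complex solutions of the eikonal equation.
\end{abstract}

\section{Introduction}

The marked length spectrum of a compact surface $(M,g)$ assigns to each free homotopy class the least length of a loop in that class. J.-P. Otal \cite{Otal} and C. Croke \cite{Croke} proved that it determines a negatively curved metric, as conjectured by K. Burns and A. Katok \cite{BK}. Whether it is enough to assume the absence of conjugate points is a natural question, recorded in \cite{BM}. We answer it for real-analytic surfaces.

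\begin{theoremalpha}\label{A}
Let $M$ be an orientable compact connected surface of genus at least two, and let $g_1,g_2$ be real-analytic metrics on $M$ without conjugate points. If they have the same marked length spectrum, then they are isometric by a diffeomorphism isotopic to the identity.
\end{theoremalpha}

For smooth metrics without conjugate points, the conclusion is known when one of them is nonpositively curved, by Croke, Fathi and Feldman \cite{CFF}, and when both have Anosov geodesic flow, by Guillarmou, Lefeuvre and Paternain \cite{GLP}. These results leave out, for instance, the first metric that fails to be Anosov along a path of Anosov metrics, unless it happens to be nonpositively curved. Analyticity is essential to our proof, and we do not settle the general $C^\infty$ case.

Theorem \ref{A} also gives a topological classification of the two flows carried by the unit tangent bundle. Horocyclic flows of surfaces without conjugate points are minimal \cite{Eb77}, and S. Burniol Clotet \cite{Bu} showed that they are uniquely ergodic when the Green bundles are continuous. In constant curvature, B. Marcus \cite{Marcus} proved that their orbits determine the surface.

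\begin{theoremalpha}\label{B}
Let $M_1,M_2$ be orientable compact connected real-analytic Riemannian surfaces of genus at least two without conjugate points.
\begin{enumerate}
\item If a homeomorphism $T^1M_1\to T^1M_2$ conjugates the geodesic flows, then $M_1$ and $M_2$ are isometric.
\item If a homeomorphism $T^1M_1\to T^1M_2$ sends unstable horocycles onto unstable horocycles, then $M_1$ and $M_2$ are homothetic.
\end{enumerate}
\end{theoremalpha}

As in \cite{PU,GLP}, we first recover the conformal structure and then conclude with an argument of Katok \cite{Ka88}. In \cite{GLP} the first step transports invariant distributions by a smooth conjugacy between the two flows. Outside the Anosov setting, equal lengths are not known to give such a conjugacy: there may be strips, and the Green bundles may be discontinuous \cite{BBB}. We work instead with one hyperbolic closed geodesic at a time. The lengths determine its Birkhoff normal form, as they do for the analytic billiards of De Simoi, Kaloshin and Leguil \cite{DKL}. What is needed is a way to pass from this local invariant to the conformal modulus of the cylinder covering $M$ along the geodesic.

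For this we solve the eikonal equation $g(\nabla u,\nabla u)=1$ for a \emph{complex} function $u$ with real period $P$ around the cylinder. The solution lives on a convex annulus, and its imaginary part changes by an amount $Q(P)$ across the annulus. When $P$ is close to the length of the geodesic, the function $Q$ is given by the normal form. When $P\to\infty$, the ratio $Q/P$ tends to the modulus. So it suffices to show that $Q$ is analytic on the whole half-line.

The difficulty is that the equation degenerates wherever $\nabla u$ is real. Positive curvature could make this happen inside the annulus. We exclude it by a maximum principle whose weight is a positive supersolution of the Jacobi equation, which exists because there are no conjugate points. The complex eikonal equation and its convex structure were studied in the plane by Magnanini and Talenti \cite{MT}. Our solutions are holomorphic curves in the twistor space of Bohr and Paternain \cite{BP}, with a boundary condition like that of LeBrun and Mason \cite{LM}, and they resemble the limit shapes of Kenyon and Okounkov \cite{KO}. We borrow this point of view, but no result from these four papers.

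Section \ref{geometry} collects the facts we need on geodesics. In Section \ref{normal} we show that the lengths determine the normal forms. Section \ref{eikonal} is devoted to the function $Q$, and the two theorems are proved in Section \ref{rigidity}.

\section{Geometry of surfaces without conjugate points}\label{geometry}

Throughout, $M$ is oriented, compact, connected and of genus at least two, and $g$ is a real-analytic metric without conjugate points, with curvature $K$. We write $\tM$ for the universal cover, $\Gamma$ for the deck group, $\varphi_t$ for the geodesic flow and $\alpha$ for the Liouville $1$-form. The vector fields $X$, $H$, $V$ on the unit tangent bundle are the horizontal lifts of $v$ and of its rotation $v^\perp$ by $\pi/2$, and the generator of rotations.

Geodesics of $\tM$ are minimizing, so two of them meet at most once. The oriented geodesics form an analytic surface $G$, on which $\dd\alpha$ induces an area form. Fix an auxiliary hyperbolic metric on $M$. Let $\partial\tM$ be its circle at infinity and $\partial^2\tM$ the set of pairs of distinct points of this circle. An element $\gamma\in\Gamma\setminus\{1\}$ has a repelling fixed point $\gamma_-$ and an attracting one $\gamma_+$, and $\ell(\gamma)$ denotes the least length of a loop in its class.

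\begin{theorem}\label{facts}\cite{Morse,Eb72,Eb77,RR}
\begin{enumerate}
\item Every geodesic of $\tM$ lies within a uniform Hausdorff distance of a hyperbolic geodesic. The endpoint map $\Xi=(\xi_-,\xi_+):G\to\partial^2\tM$ is continuous, proper and onto.
\item A point of $\tM$ is joined to a point of $\partial\tM$ by exactly one ray.
\item Each fiber of $\Xi$ is a point or a compact arc. The fiber over $(\gamma_-,\gamma_+)$ consists of axes of $\gamma$, each of which is translated by $\ell(\gamma)$.
\item The unstable horocycles form a continuous foliation of $T^1M$ with dense leaves.
\end{enumerate}
\end{theorem}

The \emph{Liouville current} is the measure $\Lambda=\Xi_*|\dd\alpha|$ on $\partial^2\tM$. By Crofton's formula, the geodesics that separate two points $x,x'$ have area $4d(x,x')$. Hence the intersection number of $\Lambda$ with $\gamma$ is a universal multiple of $\ell(\gamma)$. Since a geodesic current is determined by these intersection numbers \cite[Th\'eor\`eme 2]{Otal}, one has the following.

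\begin{theorem}\label{current}\cite{Otal,CFF}
Two metrics without conjugate points with the same marked length spectrum have the same Liouville current.
\end{theorem}

An axis of $\gamma$ is a fixed point of the map $F=\gamma^{-1}$ on $G$, and near it $F$ is the Poincar\'e map of the corresponding closed geodesic. We say that $\gamma$ is \emph{regular} if it has an axis which is a hyperbolic fixed point of $F$. By Theorem \ref{facts}(3), this axis is then the only geodesic from $\gamma_-$ to $\gamma_+$. Regular elements exist, because a geodesic flow on a higher genus surface has positive entropy and therefore hyperbolic closed orbits \cite{Ka82,LS}.

Let $\gamma$ be regular and let $(r,n)$ be Fermi coordinates along its axis, with $n>0$ on the left. The stable and unstable Jacobi fields $J^s,J^u$ do not vanish, since one zero would produce infinitely many. We choose them positive, with $J^s(J^u)'-J^u(J^s)'=1$. In particular the eigenvalues of $F$ are positive. By Moser's theorem \cite{Moser}, there are analytic coordinates $(y,z)$ on a small square $U\subset G$ around the axis in which
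\begin{equation}\label{moser}
\dd\alpha=\dd y\wedge\dd z,\qquad F(y,z)=\big(e^{\lambda(I)}y,\,e^{-\lambda(I)}z\big),\qquad I=yz,
\end{equation}
with $\lambda$ analytic and $\lambda(0)>0$. We choose them so that the geodesic $(y,z)$ is given to first order by $n=yJ^u(r)+zJ^s(r)$. The \emph{action} of $\gamma$ is the analytic germ
$$
S(I)=\ell(\gamma)+\int_0^I\lambda .
$$
We denote by $\cI$ the inverse germ of $S-\ell(\gamma)$, and we put $W^s=\{\xi_+=\gamma_+\}$ and $W^u=\{\xi_-=\gamma_-\}$.

\begin{lemma}\label{separatrices}
If $U$ is small enough, then $W^s\cap U=\{y=0\}$ and $W^u\cap U=\{z=0\}$. On $U$, the point $\xi_+$ (resp. $\xi_-$) is on the left of the axis if and only if $y>0$ (resp. $z>0$). The sets $W^s,W^u$ are closed embedded analytic lines, along which $\xi_-$ and $\xi_+$ respectively are weakly monotone. For $\sigma,\sigma'\in\Gamma$, the lines $\sigma W^s$ and $\sigma'W^u$ meet at exactly one point.
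\end{lemma}

\begin{proof}
If $\xi_+=\gamma_+$, the endpoints of the forward $F$-iterates converge monotonically to $(\gamma_-,\gamma_+)$. As $\Xi$ is proper, the iterates converge to the axis, and they stay in the domain of the coordinates if they start close enough to it. Conversely, convergence to the axis forces $\xi_+=\gamma_+$. So $W^s$ is the global stable manifold, and it equals $\{y=0\}$ near the axis. The same holds for $W^u$.

A geodesic with $z=0$ and $y>0$ small has points on the left of the axis, and does not meet the axis by Theorem \ref{facts}(2). The statement on sides follows by connectedness of the half-squares. Monotonicity holds because the fibers of $\Xi$ are connected.

Finally $\sigma\gamma_+\ne\sigma'\gamma_-$, since no element of $\Gamma$ sends $\gamma_+$ to $\gamma_-$. Thus $\sigma W^s\cap\sigma'W^u$ is a fiber of $\Xi$. If it were an arc, the two analytic lines would coincide, which is impossible because the fiber is compact.
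\end{proof}

\section{The normal form of a closed geodesic}\label{normal}

\subsection{The area of a thin box}

Let $\gamma$ be regular. Take points $p=\sigma\gamma_+$ and $q=\sigma'\gamma_-$ on the left of its axis, close to $\gamma_+$ and $\gamma_-$ respectively. For $k\ge0$ consider the box
$$
B_k=[\gamma_-,\gamma^{-k}q]\times[\gamma_+,p]\subset\partial^2\tM,
$$
where both intervals are taken on the left side. The line $\sigma W^s$ may be tangent to $W^u$. Analyticity makes this harmless, as in the argument of Conley on homoclinic tangencies (see \cite{CR}).

\begin{lemma}\label{box}
For large $k$, the lines $\sigma W^s$ and $\gamma^{-k}\sigma'W^u$ meet transversally. Moreover there are an integer $N$, an analytic germ $R$ and $E_0>0$ such that, for large $k$,
$$
\Lambda(B_k)=\max_{0\le E\le E_0}\big(L(E)-kE\big),\qquad L(E)=-\cI(E)\log E+R(E^{1/N}).
$$
The maximum is attained at a point $E_k>0$, and $E_k\to0$.
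\end{lemma}

\begin{proof}
The line $\sigma W^s$ meets $W^u$ at a single point $(y_0,0)\in U$, with $y_0>0$. By Lemma \ref{separatrices} it has a branch at this point in $\{z>0\}$. On this branch $I$ is a nonconstant analytic function of the parameter. So the branch is given by $\log y=A_1(I)$ for $0\le I\le I_0$, where $A_1$ is an analytic function of a root of $I$. In the same way $\sigma'W^u$ has a branch $\log z=A_2(I)$ starting on the positive $z$-axis. By \eqref{moser}, the image of the second branch under $F^k$ is
$$
\log y=\log I-A_2(I)+k\lambda(I),
$$
as long as it stays in $U$. It meets the first branch at the zeros of
$$
D_k(I)=A_1(I)+A_2(I)-\log I-k\lambda(I).
$$
We have $D_k(0^+)=+\infty$, and $D_k(I_0)<0$ for large $k$. At a zero, $k=O(|\log I|)$ and $I\to0$ as $k\to\infty$, so $ID_k'(I)=-1+o(1)$. Hence there is a single zero $I_k$, it is simple, and $I_k\to0$. This proves transversality.

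The two branches and the coordinate axes bound the disc
$$
\Omega_k=\{0<I<I_k,\ \log I-A_2(I)+k\lambda(I)<\log y<A_1(I)\}\subset U.
$$
By the monotonicity in Lemma \ref{separatrices}, and since each corner of $B_k$ has a single preimage, $\Xi^{-1}(\partial B_k)=\partial\Omega_k$. The preimage of the interior of $B_k$ is nonempty, open and relatively compact, with boundary in $\partial\Omega_k$. So it equals $\Omega_k$. Since $\dd y\wedge\dd z=\dd\log y\wedge\dd I$, we get
$$
\Lambda(B_k)=\int_0^{I_k}D_k=\max_{0\le I\le I_0}\Big(\int_0^I(A_1+A_2)-I\log I+I-k\big(S(I)-\ell(\gamma)\big)\Big).
$$
It remains to substitute $I=\cI(E)$ and to note that $\log(\cI(E)/E)$ is analytic.
\end{proof}

\begin{proposition}\label{sameaction}
Let $g_1,g_2$ be as in Theorem \ref{A}, with the same marked length spectrum. If $\gamma$ is regular for $g_1$, then it is regular for $g_2$, and its two actions are equal.
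\end{proposition}

\begin{proof}
The current $\Lambda$ is common to both metrics. Let $B$ be a product of small closed intervals around $\gamma_-$ and $\gamma_+$, and let $B^{(k)}=\bigcap_{|j|\le k}\gamma^jB$. For $g_1$, the compact sets $\Xi^{-1}(B^{(k)})$ shrink to the axis, so \eqref{moser} shows that $\Lambda(B^{(k)})$ decays exponentially. Suppose $\gamma$ is not regular for $g_2$. Then at a $g_2$-axis the eigenvalues of $F$ have modulus one. For each $\varepsilon>0$, the maps $F^{\pm1}$ are $e^\varepsilon$-Lipschitz near this axis in a suitable norm. So the preimage of $B^{(k)}$ contains a ball of radius $c_\varepsilon e^{-\varepsilon k}$, a contradiction.

Now apply Lemma \ref{box} to both metrics, with the same $p$ and $q$. The two maxima are equal. Therefore $L_1\ge L_2$ at the maximum point for $g_1$, and $L_2\ge L_1$ at the maximum point for $g_2$. Thus $L_1-L_2$ vanishes along a sequence of positive numbers tending to $0$. If $\cI_1\neq\cI_2$, then along this sequence $\log E$ would equal a meromorphic function of a root of $E$, which is impossible. So $\cI_1=\cI_2$. Since the lengths of $\gamma$ agree, so do the actions.
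\end{proof}

\subsection{A large set of regular elements}

Fix a regular $\gamma$. Call $\sigma\in\Gamma$ \emph{transverse} if it does not fix $\gamma_+$ and $\sigma W^s$ meets $W^u$ transversally.

\begin{lemma}\label{many}
The points $\sigma\gamma_+$, with $\sigma$ transverse, are dense in $\partial\tM$. If $\sigma_1,\sigma_2$ are transverse, then $\gamma^j\sigma_1\gamma^k\sigma_2$ is regular for all large $j$ and $k$.
\end{lemma}

\begin{proof}
Let $\omega\in\Gamma$ not fix $\gamma_\pm$. For large $i$, put $\sigma'=\gamma^{-i}\omega^{-1}$, so that $q=\sigma'\gamma_-$ is close to $\gamma_-$. Reversing the orientation of $M$ if needed, we may assume that $q$ is on the left. Choose $p=\sigma\gamma_+$ as in Lemma \ref{box}. That lemma says that $\omega\gamma^{i+k}\sigma$ is transverse for large $k$. Since $\omega\gamma^{i+k}\sigma\gamma_+\to\omega\gamma_+$ and the orbit $\Gamma\gamma_+$ is dense, the first claim follows.

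The geodesics from $\gamma_-$ to $\sigma_1\gamma_+$ and to $\sigma_2\gamma_+$ project to transverse homoclinic orbits of the closed geodesic. Together with it they form a hyperbolic set. For large $j,k$, the shadowing lemma gives a hyperbolic closed orbit which follows the two homoclinic orbits in turn and lies in the class of $\gamma^j\sigma_1\gamma^k\sigma_2$.
\end{proof}

\section{A family of complex solutions of the eikonal equation}\label{eikonal}

In this section $\gamma$ is regular and $\ell=\ell(\gamma)$. The cylinder $M_\gamma=\tM/\langle\gamma\rangle$ is conformal to $\R/\Z\times(0,m_\gamma)$. Here $\pi/m_\gamma$ is the length of $\gamma$ in the hyperbolic metric conformal to $g$. Our aim is the following statement.

\begin{theorem}\label{continuation}
There is a real-analytic function $Q$ on $(\ell,\infty)$ such that $Q(S(I))=\pi I$ for small $I>0$, and $Q(P)/P\to m_\gamma$ as $P\to\infty$.
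\end{theorem}

\subsection{Admissible tori}

In the conformal coordinates $x=(x_1,x_2)$, with $x_1$ increasing along $\gamma$, we have $g=e^{2\rho}|\dd x|^2$ with $\rho$ analytic. Extend $\rho$ holomorphically to a conjugation-invariant neighborhood $\mathcal O$ of $M_\gamma$ in $\C/\Z\times\C$. On $Y=\mathcal O\times\C/2\pi\Z$, which complexifies $T^1M_\gamma$, consider
\begin{align*}
\alpha&=e^{\rho}(\cos\Theta\,\dd x_1+\sin\Theta\,\dd x_2),\\
X&=e^{-\rho}\big(\cos\Theta\,\partial_1+\sin\Theta\,\partial_2+(\rho_2\cos\Theta-\rho_1\sin\Theta)\,\partial_\Theta\big),
\end{align*}
where $\rho_j=\partial_j\rho$. Then $\alpha$ is a holomorphic contact form with Reeb field $X$. For real $x$ we write $\Theta=\theta+i\tau$, and we let $v$ be the real unit vector with angle $\theta$. We abbreviate $s=\sinh\tau$ and $c=\cosh\tau$. The projection of $X$ to the base is then $e=cv+isv^\perp$, and $\alpha=\langle e,\dd x\rangle$.

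Let $T=\R/\Z\times\R/2\Z$, with coordinates $(a,t)$.

\begin{definition}
A smooth map $\iota=(x,\Theta):T\to Y$ is an \emph{admissible torus} if:
\begin{enumerate}
\item $x$ is real and $\iota(a,-t)=\overline{\iota(a,t)}$;
\item the form $\iota^*\alpha$ is closed;
\item the smooth functions $\tau/\sin\pi t$ and $\det(x_a,x_t)/\sin\pi t$ are positive;
\item the loop $x(\cdot,0)$ is in the class of $\gamma$, and $P:=\oint_{t=0}\iota^*\alpha$ is positive.
\end{enumerate}
We call $P$ the \emph{period} and $Q:=\frac1{2i}\oint_{a=0}\iota^*\alpha$ the \emph{flux}.
\end{definition}

On the annulus $A=\{0\le t\le1\}$ write $\iota^*\alpha=\dd f+i\,\dd h$, with $f$ defined modulo $P$ and $h=0$ on $t=0$. Then $h=Q$ on $t=1$, and $u=f+ih$ is the solution of the eikonal equation mentioned in the introduction.

\begin{lemma}\label{shape}
The map $x$ embeds $A$ in $M_\gamma$, as an annulus bounded by two strictly convex curves of length $P$. We have $Q>0$, and $(f,h):A\to\R/P\Z\times[0,Q]$ is a homeomorphism. It is a diffeomorphism in the interior, where
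\begin{equation}\label{metric}
\nabla f=cv,\qquad\nabla h=sv^\perp,\qquad g=c^{-2}\dd f^2+s^{-2}\dd h^2 .
\end{equation}
Near $\partial A$, $\tau$ is comparable to $\min(h,Q-h)^{1/3}$. Outside $A$, the function $f$ extends with period $P$ and $|\nabla f|\le1$, and $h$ extends by the constants $0$ and $Q$.
\end{lemma}

\begin{proof}
We have $\dd f=c\langle v,\dd x\rangle$ and $\dd h=s\langle v^\perp,\dd x\rangle$. The functions $x,\theta$ are even in $t$, and $\tau$ is odd. At $t=0$, closedness of $\dd h$ gives $\tau_t\langle v^\perp,x_a\rangle=0$. By conditions 3 and 4, $x_a$ is a positive multiple of $v$ and $\langle v^\perp,x_{tt}\rangle>0$. Closedness of $\dd f$ reads
$$
s\tau_t\langle v,x_a\rangle-s\tau_a\langle v,x_t\rangle+c\langle\nabla_tv,x_a\rangle-c\langle\nabla_av,x_t\rangle=0 .
$$
The two middle terms are $O(t^3)$. The coefficient of $t$ gives $\tau_t^2=k_g\langle v^\perp,x_{tt}\rangle$, where $k_g$ is the geodesic curvature of $x(\cdot,0)$. So this curve turns strictly toward the annulus, $f$ is arc length on it, and $h\asymp t^3\asymp\tau^3$ near it. The same holds at $t=1$. In the interior $x$ is a local diffeomorphism and \eqref{metric} holds. Thus $h$ has no interior critical point, its level sets are circles, and $f$ is a coordinate on each of them.

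Using $t^2$ and $(1-t)^2$ as coordinates near the boundary, $x$ is an immersion of $A$ with strictly convex boundary. Any two points of the universal cover of $A$ are therefore joined by a geodesic, and its image in $\tM$ is injective. Hence $x$ is an embedding and its image lifts to a convex set $\tilde A\subset\tM$.

Let $Z$ be the closure of a component of $\tM\setminus\tilde A$, with its intrinsic distance $d_Z$. A shortest path in $Z$ between two points of $\partial Z$ stays in $\partial Z$, since otherwise it would contain a geodesic chord of $\tilde A$ lying outside $\tilde A$. So $f|_{\partial Z}$ is $1$-Lipschitz for $d_Z$, and $\inf_{p\in\partial Z}(f(p)+d_Z(p,\cdot))$ is the required extension.
\end{proof}

We identify $A$ with its image. Loops in the class of $\gamma$ of bounded length stay in a compact subset of $M_\gamma$, by Theorem \ref{facts}(1). So the annuli of bounded period lie in a common compact set.

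Let $\cP$ be the set of periods of admissible tori.

\begin{lemma}\label{monotone}
The flux is a nondecreasing function $Q(P)$ of $P\in\cP$, and $Q(P)\le m_\gamma P$. If $\cP$ is unbounded, then $Q(P)/P\to m_\gamma$ as $P\to\infty$.
\end{lemma}

\begin{proof}
The map $\Phi(\xi)=(|\xi|^2-1)_+^{1/2}\,\xi/|\xi|$ is the gradient of a convex $C^1$ function. By Lemma \ref{shape}, $\nabla h=\Phi(\nabla f)^\perp$ almost everywhere on $M_\gamma$. For two admissible tori, Stokes' formula gives $\int\dd f_i\wedge\dd h_j=P_iQ_j$. Hence
$$
(P_1-P_2)(Q_1-Q_2)=\int_{M_\gamma}\big\langle\nabla f_1-\nabla f_2,\Phi(\nabla f_1)-\Phi(\nabla f_2)\big\rangle\ge0 .
$$
If $P_1=P_2$ the integrand vanishes. By convexity $\Phi(\nabla f_1)=\Phi(\nabla f_2)$, so $Q_1=Q_2$.

We have $\int_Asc=PQ$. Conformal invariance of the Dirichlet integral gives $Q^2/m_\gamma\le\int|\nabla h|^2=\int_As^2\le PQ$. On the other hand $c^2\le1+sc$, so on the compact cylinder $M_\varepsilon=\{\varepsilon\le x_2\le m_\gamma-\varepsilon\}$,
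$$
P^2(m_\gamma-2\varepsilon)\le\int_{M_\varepsilon}|\nabla f|^2\le\operatorname{Area}(M_\varepsilon)+PQ .
$$
Divide by $P^2$, and let $P\to\infty$ and then $\varepsilon\to0$.
\end{proof}

An admissible torus carries a complex structure. Indeed, $\dd\iota$ is injective modulo $\C X$. For $\tau\ne0$ this holds because $\C e$ contains no nonzero real vector. On $\partial A$ it holds because $\iota_a=|x_a|(X+k_gV)$ and $\iota_t=i\tau_tV$. The quotient $TY/\C X$ is a complex plane on which $\dd\alpha$ is nondegenerate. So condition 2 says that the image of $\dd\iota$ in this quotient is a complex line. We give $T$ the induced complex structure, for which $t\mapsto-t$ is antiholomorphic.

After reparametrizing $T$, we may assume that $w=a+ib$, with $b=mt$, is a holomorphic coordinate for some $m>0$. Then
\begin{equation}\label{dbar}
\bar\partial\iota=\mu\,X\circ\iota
\end{equation}
for a complex function $\mu$. In other words, local holomorphic first integrals of $X$ pull back to holomorphic functions. Equation \eqref{dbar} gives $\bar\partial x=\mu e$, and therefore
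\begin{equation}\label{consequences}
\det\nolimits_g(x_a,x_b)=4|\mu|^2sc,\qquad h_b=2s^2\Re\mu,\qquad\bar\partial\Theta=\rho_2\,\bar\partial x_1-\rho_1\,\bar\partial x_2 .
\end{equation}
Since $e=c^2\partial_f+is^2\partial_h$, the conformal structure on $A$ is that of the metric
\begin{equation}\label{conformal}
\dd f^2+(c/s)^4\,\dd h^2 .
\end{equation}

\subsection{Existence and deformation}

\begin{lemma}\label{start}
For small $I>0$ there is an admissible torus with period $S(I)$ and flux $\pi I$.
\end{lemma}

\begin{proof}
Consider a unit vector close to the closed geodesic, with Fermi coordinate $r$, whose geodesic has coordinates $(y_0,z_0)$ in \eqref{moser}. Put $y=y_0e^{\lambda(I)r/\ell}$ and $z=z_0e^{-\lambda(I)r/\ell}$. Then $(r,y,z)\in\R/\ell\Z\times\R^2$ are analytic coordinates near the closed orbit, and $\dd\alpha=\dd y\wedge\dd z+\ell^{-1}\lambda(I)\,\dd I\wedge\dd r$. Comparing periods along the closed orbit, we find
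\begin{equation}\label{alpha}
\alpha=\ell^{-1}S(I)\,\dd r-z\,\dd y+\text{an exact form}.
\end{equation}
All of this extends to small complex $y,z$. Measuring the angle in the Fermi frame, we have up to second order terms
$$
n=b_+y+b_-z,\qquad\Theta=u_+b_+y+u_-b_-z .
$$
Here $b_+=J^ue^{-\lambda(0)r/\ell}$ and $b_-=J^se^{\lambda(0)r/\ell}$ are positive and periodic, and $u_+=(J^u)'/J^u>u_-=(J^s)'/J^s$.

For $\varepsilon=\sqrt I$ and real $\xi$, set $r=\ell a$, $y=-\varepsilon e^{\xi-i\pi t}$ and $z=-\varepsilon e^{-\xi+i\pi t}$. The function
$$
\frac{\Im n}{\varepsilon\sin\pi t}=b_+e^\xi-b_-e^{-\xi}+O(\varepsilon)
$$
is smooth in $(\varepsilon,a,t,\xi)$ and even in $t$. By the implicit function theorem it vanishes for a smooth function $\xi=\frac12\log(b_-/b_+)+O(\varepsilon)$, even in $t$. This defines a map $\iota$ satisfying condition 1. With $b_0=\sqrt{b_+b_-}$,
$$
n_t=\varepsilon\sin\pi t\,\big(2\pi b_0+O(\varepsilon)\big),\qquad\tau=\varepsilon\sin\pi t\,\big(b_0(u_+-u_-)+O(\varepsilon)\big),
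$$
which gives condition 3. As $yz=I$ is constant, \eqref{alpha} shows that $\iota^*\alpha$ is closed, with periods $S(I)$ and $2\pi iI$.
\end{proof}

\begin{lemma}\label{open}
The set $\cP$ is open and $Q$ is real-analytic on it.
\end{lemma}

\begin{proof}
Let $\iota$ be admissible. Choose a smooth map $N:T\to\C^3$ with $\dd\alpha(N,\dd\iota(\cdot))=\dd w$. This is possible because the image of $\dd\iota$ is a complex line modulo $X$. By averaging, we may assume that $N(a,-t)=\overline{N(a,t)}$.

The map $\nu\mapsto(\iota+\nu N)^*\dd\alpha$ is holomorphic from a ball of $C^{4,1/2}(T,\C)$ to the space of complex $2$-forms of class $C^{3,1/2}$ with zero integral. Its derivative at $0$ is
$$
\nu\mapsto\dd(\nu\,\dd w)=\bar\partial\nu\,\dd\bar w\wedge\dd w,
$$
which is onto, with kernel the constants. Hence, for small $\zeta\in\C$, there is a unique small zero $\nu_\zeta=\zeta+O(\zeta^2)$ with mean $\zeta$, and it depends holomorphically on $\zeta$. It is smooth by elliptic regularity. The two periods of $\alpha$ on $\iota_\zeta=\iota+\nu_\zeta N$ are holomorphic in $\zeta$, and the derivative of the first at $0$ is $\oint_{t=0}\dd w=1$.

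For real $\zeta$, uniqueness gives $\iota_\zeta(a,-t)=\overline{\iota_\zeta(a,t)}$. It remains to make the base point real, and we do so by flowing along $X$ for a small complex time. For real $\beta_1,\beta_2$, consider the equation
$$
\frac{1}{\sin\pi t}\,\Im x\big(\varphi_{\beta_1+i\beta_2\sin\pi t}(\iota_\zeta(a,t))\big)=0 .
$$
The left side is smooth and even in $t$. It vanishes for $\zeta=\beta_1=\beta_2=0$, where its derivative in $(\beta_1,\beta_2)$ is the invertible map
$$
(\beta_1,\beta_2)\mapsto\beta_1\frac{s}{\sin\pi t}\,v^\perp+\beta_2\,cv .
$$
So it has a small solution $(\beta_1,\beta_2)(a,t)$, smooth and even in $t$. The corrected map is $C^2$-close to $\iota$, and the correction changes $\iota_\zeta^*\alpha$ by an exact form. It is therefore admissible, with the same periods as $\iota_\zeta$.
\end{proof}

\subsection{Estimates on the imaginary part of the angle}

We now show that admissible tori of bounded period do not degenerate. The weight in the maximum principle is provided by the next lemma.

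\begin{lemma}\label{weight}
For each compact set $\cK\subset M_\gamma$ there are $\kappa>0$ and a smooth function $\psi$ on $T^1M_\gamma$ such that $X^2\psi+(X\psi)^2+K\le-\kappa$ over $\cK$.
\end{lemma}

\begin{proof}
Let $W:M_\gamma\to[0,1]$ be smooth, equal to $0$ on $\cK$ and to $1$ outside a compact set. Along any geodesic, $-\partial_t^2-K$ is a nonnegative operator on $L^2(\R)$, because there are no conjugate points. For $\delta>0$, the operator $-\partial_t^2-K+W+\delta$ thus has a positive Green kernel which decays exponentially, uniformly over all geodesics. Applying this kernel to the constant $1$, we get a positive, bounded, continuous function $j_\delta$ on $T^1M_\gamma$ with
$$
X^2j_\delta+(K-W)j_\delta=\delta j_\delta-1 .
$$

We claim that $\sup j_\delta$ stays bounded as $\delta\to0$. If not, choose $v_\delta$ with $j_\delta(v_\delta)\ge\frac12\sup j_\delta$. Along a subsequence, $j_\delta(\varphi_tv_\delta)/\sup j_\delta$ converges to a bounded solution $J\not\equiv0$ of $J''+(K_\infty-W_\infty)J=0$. Here $K_\infty$ is the curvature along a geodesic of $M$, and $W_\infty\ge0$ is the limit of $W$ along the geodesics of $v_\delta$. For a compactly supported $\chi$,
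$$
0\le\int\big((\chi J)'\big)^2-K_\infty(\chi J)^2=\int(\chi')^2J^2-\int W_\infty\chi^2J^2 .
$$
Taking $\chi$ equal to $1$ on longer and longer intervals with $\int(\chi')^2\to0$, we obtain $W_\infty\equiv0$. So a subsequence of the $v_\delta$ converges to a vector whose geodesic stays in a compact subset of $M_\gamma$. This geodesic is the projection of the axis of $\gamma$, in one of its two directions, and $J$ is a bounded Jacobi field along it. This contradicts regularity and proves the claim.

For small $\delta$ we thus have $X^2j_\delta+Kj_\delta\le-\frac12$ over $\cK$. Mollifying in flow boxes, we find a smooth $j>0$ such that $j,Xj,X^2j$ are uniformly close to $j_\delta,Xj_\delta,X^2j_\delta$ over $\cK$. Take $\psi=\log j$.
\end{proof}

\begin{proposition}\label{estimate}
Given $P_1,Q_0>0$, there is $C$ such that every admissible torus with $P\le P_1$ and $Q\ge Q_0$ satisfies
$$
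C^{-1}d^{1/3}\le\tau\le Cd^{1/3}\quad\text{on }A,\qquad\text{where }d=\min(h,Q-h).
$$
\end{proposition}

\begin{proof}
The annuli lie in a fixed compact set $\cK$, and $Q\le m_\gamma P_1$. All constants below depend only on $P_1$ and $Q_0$. By \eqref{metric}, the map $(f,h)\mapsto v\in T^1M_\gamma$ has partial derivatives
\begin{equation}\label{frame}
v_f=\frac1cX+\frac{s^2}{c^2}\tau_hV,\qquad v_h=\frac1sH-\frac{c^2}{s^2}\tau_fV ,
\end{equation}
and the Gauss equation of the metric \eqref{metric} is
\begin{equation}\label{gauss}
\cD\tau=\frac K{sc},\qquad\text{where}\quad\cD u=\Big(\frac{c^2}{s^2}u_f\Big)_f+\Big(\frac{s^2}{c^2}u_h\Big)_h .
\end{equation}

\emph{Upper bound.} Let $\eta=\tau-\tanh\tau$, so that $\eta_h=(s/c)^2\tau_h$ and $\eta\le\tau^3/3$. Let $B(h)$ solve $B''=-d^{-1/3}$ with $B(0)=B(Q)=0$. Then $c_0d\le B\le C_0d$. Suppose that $\eta-kB$ has a positive maximum, for some $k>0$. The maximum is interior, and there $\tau_f=0$, $\tau_{ff}\le0$ and $\tau^3\ge3kc_0d$. By \eqref{gauss},
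$$
-kd^{-1/3}\ge\eta_{hh}\ge\frac K{sc}\ge-\max|K|\,(3kc_0d)^{-1/3}.
$$
This fails for a large enough constant $k$. So $\eta\le kC_0d$, which gives the upper bound.

\emph{Lower bound.} Take $\psi$ from Lemma \ref{weight} and $\beta\in(\frac13,\frac12)$. Consider
$$
\Psi=\log s+\psi(v)-\beta\log\big(h(Q-h)\big).
$$
By Lemma \ref{shape}, $\Psi\to+\infty$ at the boundary, so $\Psi$ has an interior minimum. At this point put
$$
\varepsilon=s+\frac{s^3}d,\qquad p=\frac{\tau_f}s,\qquad q=s\tau_h,\qquad L=\beta\Big(\frac1h-\frac1{Q-h}\Big).
$$
We will bound $\varepsilon$ from below independently of $\beta$, so assume that it is small. By \eqref{frame}, the equations $\Psi_f=\Psi_h=0$ are
$$
cp+\frac{X\psi}c+\frac{sq}{c^2}V\psi=0,\qquad cq=s^2L-s\,(H\psi-c^2p\,V\psi).
$$
Since $|L|\le1/d$, they imply
\begin{equation}\label{critical}
sq=O(\varepsilon),\qquad p=-X\psi+O(\varepsilon),\qquad cq=s^2L+O(s).
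\end{equation}
In particular, for a fixed smooth function $\chi$ evaluated at $v$, we have $\chi_f=X\chi+O(\varepsilon)$ and $\chi_h=O(1/s)$ at this point.

We compute the three terms of $s^2\cD\Psi$. First, by \eqref{gauss} and \eqref{critical},
$$
s^2\cD\log s=K-c^2p^2-\frac{q^2}{c^2}=K-(X\psi)^2-\frac{s^4L^2}{c^4}+O(\varepsilon).
$$
Second, \eqref{frame} gives
$$
\cD\psi=\Big(\frac c{s^2}X\psi+\tau_hV\psi\Big)_f+\Big(\frac s{c^2}H\psi-\tau_fV\psi\Big)_h .
$$
The mixed derivatives of $\tau$ cancel, and $\frac{\dd}{\dd\tau}(c/s^2)=-(2+s^2)/s^3$. Hence
$$
s^2\cD\psi=X^2\psi-2p\,X\psi+O(\varepsilon)=X^2\psi+2(X\psi)^2+O(\varepsilon).
$$
Third, with $L'=\dd L/\dd h$,
$$
s^2\cD\big(\beta\log(h(Q-h))\big)=\frac{s^4L'}{c^2}+\frac{2s^2qL}{c^3}=\frac{s^4L'}{c^2}+\frac{2s^4L^2}{c^4}+O(\varepsilon).
$$
The powers of $c$ can be replaced by $1$, at the cost of an error $O(s^6/d^2)=O(\varepsilon)$. We arrive at
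$$
s^2\cD\Psi=K+X^2\psi+(X\psi)^2-s^4(3L^2+L')+O(\varepsilon).
$$
Since $\beta>\frac13$,
$$
-(3L^2+L')=(\beta-3\beta^2)\Big(\frac1{h^2}+\frac1{(Q-h)^2}\Big)+\frac{6\beta^2}{h(Q-h)}\le\frac{3}{Q_0d},
$$
and $s^4/d=O(\varepsilon)$. At a minimum $\cD\Psi\ge0$, so $0\le-\kappa+O(\varepsilon)$.

Thus $\varepsilon$ is bounded below. As $d$ is bounded above, $s\ge c_1d^{1/3}$ at the minimum point. This gives a lower bound for $\min\Psi$ that does not depend on $\beta$. Letting $\beta\to\frac13$, we get $s\ge c_2d^{1/3}$ on all of $A$, and the lower bound follows.
\end{proof}

\subsection{Continuation to all periods}

\begin{proposition}\label{closed}
If an increasing sequence in $\cP$ has a finite limit, then the limit is in $\cP$.
\end{proposition}

\begin{proof}
Let $\iota_k$ be the corresponding tori, in their holomorphic coordinates. By Lemma \ref{monotone}, Proposition \ref{estimate} applies to them with one constant $C$.

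\emph{Convergence.} Define $\hat h$ by $\dd\hat h=d^{-2/3}\dd h$. The metric \eqref{conformal} is uniformly equivalent to $\dd f^2+\dd\hat h^2$. So the moduli $m_k$ are bounded above and below, and the maps $w\mapsto(f,\hat h)$, extended by reflection, are uniformly quasiconformal homeomorphisms between flat tori. After normalizing $f(0)=0$, they are bounded in $W^{1,p}$ for some $p>2$, and a subsequence converges uniformly to a homeomorphism \cite{AIM}.

By \eqref{metric}, $x$ is uniformly Lipschitz as a function of $(f,\hat h)$. So the base maps of the $\iota_k$ are bounded in $W^{1,p}(T)$. The angle $\Theta$ lifts to a function $T\to\C$: the angle $\theta$ is even in $t$, and the tangent of the simple essential curve $x(\cdot,0)$ has rotation number zero. Its mean is real, by symmetry. By \eqref{consequences} and the Calder\'on--Zygmund inequality, the angles are also bounded in $W^{1,p}(T)$, modulo $2\pi\Z$.

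A subsequence of $\iota_k$ therefore converges, uniformly and weakly in $W^{1,p}$, to a map $\iota$. It has the symmetry of condition 1 and the right homotopy class, and $\iota^*\alpha=\dd f+i\,\dd h$ with the limiting period and flux. The inequalities of Proposition \ref{estimate} pass to the limit, so $\tau>0$ in the interior of $A$. Local holomorphic first integrals of $X$ pull back by $\iota$ to holomorphic functions of $w$.

\emph{Regularity.} Where $\tau\ne0$, the real $4$-manifold $\{\Im x=0\}$ is transverse to $\C X$. Two independent first integrals are analytic coordinates on it, so $\iota$ is real-analytic there.

Consider now a point $w_0$ with $b=0$; the other boundary circle is treated in the same way. Use Fermi coordinates $(r,n)$ and the corresponding angle along the geodesic of $\iota(w_0)$. Let $z_1,z_2$ be the first integrals equal to $n$ and $\Theta$ on $r=0$. At real base points, $\Im z_j=\tau A_j(r,n,\theta,\tau)$ with $A_j$ analytic, $A_2(0)=1$, and $A_1=-r$ to first order. Hence
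$$
(\Re z_1,\ \Re z_2,\ \Im z_2,\ A_1/A_2)
$$
are analytic coordinates near $\iota(w_0)$ on $\{\Im x=0\}$. The harmonic function $\Im z_2\circ\iota$ vanishes for $b=0$ and is positive for $b>0$. By Hopf's lemma it is $b$ times a positive analytic function. Since $\Im z_1\circ\iota$ also vanishes for $b=0$, the ratio $(A_1/A_2)\circ\iota$ is analytic. So $\iota$ is real-analytic near $w_0$, and $\tau_b(w_0)>0$. It follows that \eqref{dbar} and \eqref{consequences} hold for $\iota$.

\emph{Nondegeneracy.} By \eqref{consequences}, it only remains to show that $\mu$ does not vanish. On $b=0$ we have $x_b=0$, so $\mu$ is real, and \eqref{consequences} gives
$$
h=\tfrac23\,\mu(a,0)\,\tau_b(a,0)^2\,b^3+O(b^4).
$$
The bound $\tau^3\le C^3h$ then forces $\mu(a,0)>0$. Likewise $\mu>0$ on the other boundary circle. In the interior $e$ and $\bar e$ are independent, so the identity $\nabla_w(\mu e)=\nabla_{\bar w}(\bar\mu\bar e)$, which expresses the symmetry of the second derivatives of $x$, gives $|\partial\mu|\le C'|\mu|$ locally. By the similarity principle, the zeros of $\mu$ are isolated and have negative index. Their total index is zero, since $\mu$ is positive on $\partial A$. So there are no zeros, and $\iota$ is admissible.
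\end{proof}

\begin{proof}[Proof of Theorem \ref{continuation}]
Since $S'(0)>0$, Lemma \ref{start} shows that $\cP$ contains an interval $(\ell,\ell+\varepsilon)$, on which $Q(S(I))=\pi I$. By Lemma \ref{open} and Proposition \ref{closed}, $\cP$ contains $(\ell,\infty)$ and $Q$ is analytic there. The limit is given by Lemma \ref{monotone}.
\end{proof}

\section{Rigidity of the metric and of the flows}\label{rigidity}

\subsection{Proof of Theorem \ref{A}}

Let $g_1,g_2$ have the same marked length spectrum. Uniformizing their conformal structures gives two Fuchsian representations $\varrho_1,\varrho_2:\Gamma\to\mathrm{PSL}_2(\R)$.

\begin{proposition}\label{sameconformal}
The representations $\varrho_1$ and $\varrho_2$ are conjugate in $\mathrm{PSL}_2(\R)$.
\end{proposition}

\begin{proof}
Let $\gamma$ be any regular element for $g_1$. By Proposition \ref{sameaction}, it is regular for $g_2$ with the same action. The two functions $Q$ of Theorem \ref{continuation} then agree near $\ell(\gamma)$, and so everywhere. Hence the two moduli $m_\gamma$ agree, which means that
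\begin{equation}\label{traces}
|\operatorname{tr}\varrho_1(\gamma)|=|\operatorname{tr}\varrho_2(\gamma)|\qquad\text{for every regular }\gamma .
\end{equation}

Fix one regular $\gamma$, and conjugate so that $\varrho_1(\gamma)=\varrho_2(\gamma)=\operatorname{diag}(\mu,\mu^{-1})$ with $\mu>1$. Let $\phi$ be the orientation-preserving homeomorphism of $\R\cup\{\infty\}$ that conjugates $\varrho_1$ to $\varrho_2$. Let $\sigma_1,\sigma_2$ be transverse for $g_1$, and denote by $\left(\begin{smallmatrix}a_i&b_i\\c_i&d_i\end{smallmatrix}\right)$ the matrix of $\sigma_i$ in one of the two representations. Its entries are nonzero, since $\sigma_i$ moves both fixed points of $\gamma$ off $\{\gamma_-,\gamma_+\}$. The trace of $\gamma^j\sigma_1\gamma^k\sigma_2$ is
$$
a_1a_2\,\mu^{j+k}+b_1c_2\,\mu^{j-k}+c_1b_2\,\mu^{k-j}+d_1d_2\,\mu^{-j-k}.
$$
By Lemma \ref{many} and \eqref{traces}, its absolute value is the same in both representations for all large $j,k$. So $b_1c_2/(a_1a_2)$ is the same in both.

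Now $a_2/c_2$ is the point $\sigma_2\gamma_+$. Keeping $\sigma_1$ fixed, we see that $\phi$ is multiplication by one constant on all the points $\sigma_2\gamma_+$ with $\sigma_2$ transverse. These points are dense, so $\phi$ is a M\"obius map.
\end{proof}

After pulling back $g_2$ by a diffeomorphism isotopic to the identity, we may thus assume that $g_2=\omega^2g_1$ for a positive function $\omega$. We finish with a version of the argument in \cite{Ka88}.

First, $|d_1-d_2|$ is bounded on $\tM\times\tM$. Indeed, by Theorem \ref{facts}(1) there is $R$ with the following property. If the hyperbolic geodesic with endpoints $(\xi_-,\xi_+)$ stays at distance more than $R$ from $x$ and $x'$, then it separates $x$ from $x'$ if and only if the $g_i$-geodesics with these endpoints do. The remaining pairs of endpoints have uniformly bounded $\Lambda$-measure. The bound now follows from Crofton's formula and Theorem \ref{current}.

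Consequently the integral of $\omega$ along any $g_1$-geodesic segment of length $t$ is at least $t-C$. Averaging with respect to the Liouville measure of $g_1$ and letting $t\to\infty$, we get $\int\omega\,\dd A_1\ge\int\dd A_1$, where $\dd A_1$ is the area of $g_1$. Exchanging the two metrics gives $\int\omega\,\dd A_1\ge\int\omega^2\,\dd A_1$. The sum of these inequalities is $\int(\omega-1)^2\dd A_1\le0$, so $\omega=1$. This proves Theorem \ref{A}.\qed

\subsection{Proof of Theorem \ref{B}}

Let $\Phi:T^1M_1\to T^1M_2$ be the homeomorphism. The fiber generates the center of $\pi_1(T^1M_i)$, so $\Phi$ induces an isomorphism $\pi_1(M_1)\to\pi_1(M_2)$. This isomorphism is realized by a diffeomorphism, which we use to identify $M_1$ with $M_2$. Theorem \ref{A} still applies after this identification, because its proof uses the analyticity of each metric separately. The map $\Phi$ lifts to a $\Gamma$-equivariant homeomorphism $\tilde\Phi$ between the unit tangent bundles of $\tM$, and $\tilde\Phi$ moves base points by a bounded distance.

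If $\Phi$ conjugates the geodesic flows, it sends a closed geodesic to a closed geodesic of the same class and the same length. By Theorem \ref{facts}(3) the marked length spectra agree, and Theorem \ref{A} gives the first statement.

Suppose now that $\Phi$ preserves the unstable horocycles. We follow the idea used in negative curvature \cite{Marcus,Abe}. A horocycle of $\tM$ accumulates at infinity only at its center, so $\tilde\Phi$ preserves centers. For $v\in T^1\tM$ and $t\in\R$, there is thus a unique number $D_t(v)$ such that the $g_2$-geodesic flow at time $D_t(v)$ carries the horocycle of $\tilde\Phi(v)$ to that of $\tilde\Phi(\varphi_tv)$. This number is continuous in $(t,v)$, invariant under $\Gamma$, and constant along horocycles. By Theorem \ref{facts}(4) it does not depend on $v$. It is then additive in $t$, so $D_t=kt$ for a constant $k$.

Take $v$ tangent to a $g_1$-axis of an element $\gamma$, so that $\gamma v=\varphi_{\ell_1(\gamma)}v$. The horocycle of $\tilde\Phi(v)$ is centered at $\gamma_-$, and $\gamma$ shifts such a horocycle by $\ell_2(\gamma)$. Hence $\ell_2(\gamma)=k\,\ell_1(\gamma)$ for all $\gamma$. In particular $k>0$, and Theorem \ref{A} applied to $k^2g_1$ and $g_2$ concludes the proof.\qed

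\end{document}
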